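\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{coralpha}[thmalpha]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\spann}{span}
\DeclareMathOperator{\Mat}{Mat}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbZ}{\mathbb Z}

\title{Subfactors with property (T) via triangles of algebras}
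\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Popa showed that every subfactor planar algebra is the standard invariant of an inclusion of ${\rm II}_1$ factors.
We show that the factors can always be chosen to have property (T).
As a corollary, a set of admissible Jones indices is realized by irreducible subfactors of a single property (T) factor if and only if it is countable.
Our main tool is an analog for tracial algebras of the Gersten-Stallings theorem on triangles of groups.
We use it to enlarge a given Jones tower to a Markov tower which has the same Jones projections and Pimsner-Popa basis, and whose first algebra is generated by three finite groups.
\end{abstract}

\section{Introduction}

The index of a subfactor lies in the set
$\mathcal J=\{4\cos^2(\pi/n)\mid n\geq 3\}\cup[4,\infty)$ whenever it is finite \cite{Jon83}.
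Every value in $\mathcal J$ is attained by an irreducible subfactor \cite{Jon83,Pop93}, and every subfactor planar algebra is a standard invariant \cite{Pop95,Jon99}.
The factors in these realization theorems come from amalgamated free products, and one can take them to be $L(\mathbb F_\infty)$ \cite{PS03}.
Which invariants survive when the factor is required to have some other property is a much more delicate question; see \cite{Pop23}.

We answer this question for property (T) in the sense of Connes and Jones \cite{CJ85}.
Rigidity is known to restrict the index.

\begin{thm}[{\cite[\S4.5]{Pop86}}]
\label{thm:Countable}
The indices of the subfactors of a ${\rm II}_1$ factor with property {\rm(T)} form a countable set.
\end{thm}

For group factors, the problem of finding these indices goes back to de la Harpe \cite{dlH95}.
Property (T) factors have been constructed which:
\begin{itemize}
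\item
have a given countable group inside their outer automorphism group, by Rips constructions with Kazhdan kernel \cite{OW07,BO08},
\item
contain a given separable tracial von Neumann algebra \cite{CDI23},
\item
have exactly the positive integers as their finite indices \cite{CL25}, and
\item
have nontrivial fundamental group \cite{FG26}.
\end{itemize}
The last examples have reducible, locally trivial subfactors of non-integer index.
These constructions supply symmetries which come from groups.
To our knowledge, it was not known whether a property (T) factor can have a subfactor of index $4\cos^2(\pi/5)$, or an irreducible subfactor of transcendental index.
We show that property (T) puts no restriction on the standard invariant.

\begin{thmalpha}[Realization]
\label{thm:Main}
Let $(\cP^a_\bullet)_a$ be a countable family of subfactor planar algebras.
There is a ${\rm II}_1$ factor $R$ with property {\rm(T)}, and for each $a$ an extremal inclusion $R\subset R^a_1$ of property {\rm(T)} factors whose planar algebra is $\cP_\bullet^a$.
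\end{thmalpha}

In particular, Theorem \ref{thm:Countable} is sharp.

\begin{coralpha}
\label{cor:Main}
\mbox{}
\begin{enumerate}[label={\rm(\arabic*)}]
\item
A subset of $\mathcal J$ is contained in the set of indices of irreducible subfactors of some property {\rm(T)} ${\rm II}_1$ factor if and only if it is countable.
\item
Every finitely generated unitary tensor category is a full tensor subcategory of the bimodules over a property {\rm(T)} ${\rm II}_1$ factor.
One such factor works for all unitary fusion categories at once.
\end{enumerate}
\end{coralpha}

To identify the planar algebra in the last step, we use an argument of Coles, Huston, Penneys, and Srinivas \cite{CHPS}, which extends \cite{JP11}.
They regard a module for a planar algebra $\cP_\bullet$ as a larger tower of algebras with the same Jones projections.
They then embed $\cP_\bullet$ in the relative commutant planar algebra of the larger tower, computing left capping with a Pimsner-Popa basis.
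Their towers are finite dimensional, so the target is a graph planar algebra.
We run the same argument for a tower whose first algebra has property (T).

Given the Jones tower $N=M_0\subset M_1\subset\cdots$ of a subfactor with planar algebra $\cP_\bullet$, our larger tower is
$$
R_n:=\spann(M_nR),
$$
where $R\supset N$ is generated by three finite groups which commute with each $\cP_{n,+}=N'\cap M_n$.
We need two kinds of relations between these groups.
\begin{enumerate}[label={\rm(\arabic*)}]
\item
Any two of them generate a finite dimensional algebra, and their spaces of central vectors in any bimodule are almost orthogonal modulo their intersection.
This gives property (T) by the method of \cite{DJ02,EJ10}.
\item
They generate $N$, along with all coefficients which appear when a group element is moved past a Pimsner-Popa basis for $M_1$ over $N$.
This makes each $R_n$ an algebra, and it is modeled on the Rips construction \cite{Rip82,OW07}.
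\end{enumerate}
The relations in (2) are not group relations, so small cancellation theory does not produce a trace compatible with them.
We get the trace from the next theorem.
A \emph{triangle} over a base algebra $Z$ consists of three algebras $\cA_1,\cA_2,\cA_3$ and, for each pair of them, a tracial algebra in which the pair is free over $Z$ up to length $16$, subject to an algebraic splitting condition; see Definition \ref{def:Triangle}.

\begin{thmalpha}
\label{thm:Triangle}
The three tracial algebras of a triangle admit trace-preserving embeddings into one tracial von Neumann algebra, and these embeddings agree on $\cA_1$, $\cA_2$, and $\cA_3$.
\end{thmalpha}

For group algebras, this follows from the Gersten-Stallings theorem \cite{Sta91}.
Triangles of finite groups with large girth and property (T) appear in \cite{LMW19}.
We prove Theorem \ref{thm:Triangle} in \S\ref{sec:Triangles}.
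We build the algebras carrying the relations (1) and (2) in \S\ref{sec:Finite} and \S\ref{sec:Absorbing} respectively, and we assemble them in \S\ref{sec:Realization}.

\section{Triangles of tracial algebras}
\label{sec:Triangles}

In this section, we construct a representation of a triangle one layer at a time, and we show that its vacuum state is a trace.
We then compute a relative commutant in the resulting von Neumann algebra.
All traces are denoted by $\tau$, and all conditional expectations and embeddings preserve them.

\subsection{Algebras over a base}

We fix a tracial von Neumann algebra $Z$.

\begin{defn}
An \emph{algebra over $Z$} is a $*$-subalgebra $\cA$ of a tracial von Neumann algebra which contains $Z$ unitally.
We write $\cA^\circ$ for the kernel of $E_Z$ on $\cA$, and we call an element \emph{neutral} if it commutes with $Z$.
A subalgebra $\cA_0\subset\cA$ over $Z$ is \emph{complemented} if the conditional expectation onto its weak closure maps $\cA$ into $\cA_0$.
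\end{defn}

\begin{nota}
For algebras $\cA,\cA'$ over $Z$, we write $\cA*\cA'$ for the $*$-algebra they generate in the free product of their weak closures with amalgamation over $Z$.
For an algebra $W$ over $\bbC$, we write $W_Z$ for the algebraic tensor product $Z\otimes W$.
For a group $K$, we write $Z[K]:=\bbC[K]_Z$.
\end{nota}

Being complemented is transitive.
A free product of complemented subalgebras is complemented, since the conditional expectation acts on reduced words one letter at a time.

Let $\mu$ be a Haar unitary which is free from a copy of $\Mat_n(\bbC)$ with matrix units $e_{ij}$.
They generate the $*$-algebra $\Mat_n(\bbC)\otimes W_n$, where $W_n$ is generated by the elements
\begin{equation}
\label{eq:Brown}
w_{ij}:=\sum_k e_{ki}\,\mu\, e_{jk},
\end{equation}
and $\mu$ corresponds to the matrix $w=(w_{ij})$.
This is Brown's algebra with McClanahan's trace \cite{Bro81,McC92}.
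Note that $W_1=\bbC[\mu,\mu^{-1}]$.

\begin{lem}
\label{lem:Twist}
Suppose $\cD$ is an algebra over $Z$, and $x\in\Mat_n(\cD)$ is a unitary with neutral entries.
There is a trace-preserving $*$-automorphism of $\cD*(W_n)_Z$ which fixes $\cD$ and sends $w$ to $xw$.
\end{lem}
\begin{proof}
The algebra $\Mat_n(\cD*(W_n)_Z)$ is the free product of $\Mat_n(\cD)$ and $\Mat_n(Z)*Z[\langle w\rangle]$ with amalgamation over $\Mat_n(Z)$.
Thus it is generated by $\Mat_n(\cD)$ and the neutral Haar unitary $w$, which are free over $Z$.
Explicitly, this means that
$$
E_Z(y_0w^{\epsilon_1}y_1\cdots w^{\epsilon_p}y_p)=0
$$
for all $p\geq1$, signs $\epsilon_i$, and $y_i\in\Mat_n(\cD)$ such that $E_Z(y_i)=0$ whenever $\epsilon_i\neq\epsilon_{i+1}$.
Since $x$ is neutral, $E_Z(x^*yx)=E_Z(y)$, so $xw$ has the same property.
As $xw$ and $\Mat_n(\cD)$ also generate, we get an automorphism which fixes $\Mat_n(\cD)$.
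We restrict it to the commutant of $\Mat_n(\bbC)$.
\end{proof}

\subsection{Triangles and strings}

Suppose $\cB$ is an algebra over $Z$ which is generated by subalgebras $\cA$ and $\cA'$ over $Z$.
A \emph{word of length $\ell\geq1$} is an alternating product of $\ell$ elements of $\cA^\circ$ and $\cA'^\circ$, and the words of length $0$ are the elements of $Z$.
Let $\cB^{\leq\ell}$ be the span of the words of length at most $\ell$, and let $\cB^{>\ell}$ be its orthogonal complement in $\cB$ for the trace inner product.
Both are $Z$-bimodules, and $\cB^{\leq\ell}\cB^{\leq\ell'}\subset\cB^{\leq\ell+\ell'}$.

\begin{defn}
\label{def:Triangle}
We call $(\cB;\cA,\cA')$ a \emph{face} if:
\begin{enumerate}[label={\rm(F\arabic*)}]
\item
\label{F:girth}
(girth) $E_Z$ vanishes on the words of lengths $1,\dots,16$, and
\item
\label{F:split}
(splitting) $\cB=\cB^{\leq7}+\cB^{>7}$.
\end{enumerate}
A \emph{triangle} consists of algebras $\cA_n$ and $\cB_n$ over $Z$ for $n\in\bbZ/3$, with embeddings of $\cA_n$ and $\cA_{n+1}$ in $\cB_n$ which fix $Z$, such that each $(\cB_n;\cA_n,\cA_{n+1})$ is a face.
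\end{defn}

\begin{lem}
\label{lem:Subface}
Suppose $(\cB;\cA,\cA')$ is a face, and $\cA_0\subset\cA$ is a complemented subalgebra which generates $\cB$ together with $\cA'$.
Then $(\cB;\cA_0,\cA')$ is a face.
\end{lem}
\begin{proof}
Only \ref{F:split} needs proof, and it suffices to split a word $y$ of length at most $7$ for $(\cA,\cA')$.
Let $y_0$ be obtained from $y$ by applying the conditional expectation onto $\cA_0$ to each letter from $\cA$.
By \ref{F:girth}, inner products of words of length at most $7$ are the same as in $\cA*\cA'$.
Hence $y-y_0$ is orthogonal to all words of length at most $7$ for $(\cA_0,\cA')$.
\end{proof}

For the rest of this section, we fix a triangle.

\begin{defn}
A \emph{letter of type $n$} is an element of $\cA_n^\circ$, and a \emph{block of type $n$} is an element of $\cB_n^{>3}$.
Letters and blocks are called \emph{tokens}.
The tokens which \emph{belong to} $\cB_n$ are the letters of types $n$ and $n+1$ and the blocks of type $n$.
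In a sequence of tokens, a \emph{run} is a sequence of consecutive letters which belong to one $\cB_n$.
A \emph{string} is a nonempty finite sequence of tokens such that:
\begin{enumerate}[label={\rm(S\arabic*)}]
\item
\label{S:letters}
adjacent letters have different types,
\item
\label{S:blocks}
no block of type $n$ is adjacent to a token which belongs to $\cB_n$, and
\item
every run has length at most $12$.
\end{enumerate}
A string is \emph{strict} if its runs have length at most $8$ and its blocks of type $n$ lie in $\cB_n^{>7}$.
\end{defn}

In a common representation of the $\cB_n$, we identify a string with the product of its tokens.

\subsection{The tower of a triangle}

Let $A_n$ and $B_n$ be the weak closures of $\cA_n$ and $\cB_n$.
From now on, subscripts on algebras are integers read modulo $3$.
For an inclusion $A\subset B$ of tracial von Neumann algebras and a normal $A$-module $Y$, the induced module $B\otimes_AY$ has inner product
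$\langle b\otimes\eta,b'\otimes\eta'\rangle=\langle E_A(b'^*b)\eta,\eta'\rangle$.

\begin{prop}
\label{prop:Tower}
Set $C_{-2}=C_{-1}=0$ and $C_0=L^2(B_0)$.
There are Hilbert spaces $C_n$ for $n\geq1$, and normal representations of $B_n$ on
$H_n:=C_{n-2}\oplus C_{n-1}\oplus C_n$ for $n\geq0$, with $H_0$ the standard representation, such that:
\begin{enumerate}[label={\rm(T\arabic*)}]
\item
\label{T:agree}
The subspace $C_{n-2}\oplus C_{n-1}$ is invariant under $A_n$, which acts on it as in $H_{n-1}$.
The subspace $C_{n-2}$ is invariant under $A_{n+1}=A_{n-2}$, which acts on it as in $H_{n-2}$.
\item
\label{T:word}
A word in $\cB_n$ of length at most $12$ whose rightmost letter has type $n+1$ maps $C_{n-1}$ into $C_n$.
\item
\label{T:block}
A block of type $n$ maps $C_{n-2}\oplus C_{n-1}$ into $C_n$.
\end{enumerate}
\end{prop}
\begin{proof}
There is nothing to check for $n=0$.
Let $n\geq1$, and put $P:=C_{n-2}$.
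Taking orthogonal complements in \ref{T:agree} for $n-1$ and $n-2$, we see that $P\oplus C_{n-1}$ is an $A_n$-submodule of $H_{n-1}$, and $P$ is an $A_{n+1}$-submodule of $H_{n-2}$.
By \ref{T:word} for $n-1$, we have $\cA_n^\circ P\subset C_{n-1}$.
Hence $\overline{A_nP}\cong A_n\otimes_ZP$, and
$$
C_{n-1}=\overline{\cA_n^\circ P}\oplus Y,
$$
where $Y$ is the $A_n$-module orthogonal to $\overline{A_nP}$.
We define
$$
H_n:=(B_n\otimes_{A_{n+1}}P)\oplus(B_n\otimes_{A_n}Y).
$$
By \ref{F:girth}, $E_{A_{n+1}}$ restricts to $E_Z$ on $A_n$.
So the map $a\xi+\eta\mapsto(a\otimes\xi,1\otimes\eta)$, for $a\in A_n$, $\xi\in P$, and $\eta\in Y$, is an isometry from $P\oplus C_{n-1}$ into $H_n$.
Let $C_n$ be the orthogonal complement of its range.
Then \ref{T:agree} holds.

Let $y$ be a word as in \ref{T:word}.
For $a\in\cA_n^\circ$, $a'\in\cA_n$, and $c\in\cA_{n+1}$, both $a'y$ and $a'yac$ are sums of words with lengths between $1$ and $15$.
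By \ref{F:girth},
$$
E_{A_n}(y)=0
\qquad\text{and}\qquad
E_{A_{n+1}}(a'ya)=0.
$$
These equations say that $yY$ and $yaP$ are orthogonal to $P\oplus C_{n-1}$, which proves \ref{T:word}.
When $y$ is a block, the same equations hold for all $a,a'\in\cA_n$, which proves \ref{T:block}.
\end{proof}

Let $V:=\bigoplus_{n\geq0}C_n$.
For each $i\in\bbZ/3$, the space $V$ is the direct sum of the $H_n$ with $n\equiv i$, so $B_i$ acts on $V$.
By \ref{T:agree}, the two resulting actions of each $A_i$ agree.
Let $\cU\subset B(V)$ be the $*$-algebra generated by the $\cB_i$, and let $\varphi$ be the vector state of $\Omega:=1\in L^2(B_0)$.

\begin{lem}
\label{lem:Escape}
The state $\varphi$ vanishes on every string.
\end{lem}
\begin{proof}
If all tokens belong to $\cB_0$, then the string is a run or a block, and its trace is zero.
Otherwise, we apply the tokens to $\Omega$ from right to left.
After the longest initial stretch of tokens belonging to $\cB_0$, the vector lies in $C_0$.

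Suppose that the current vector lies in $C_n$, and that the next token does not belong to $\cB_n$.
There are three cases.
\begin{itemize}
\item
It is a letter of type $n+2$.
We apply the longest run of letters belonging to $\cB_{n+1}$ which starts with it.
By \ref{T:word}, the result lies in $C_{n+1}$.
\item
It is a block of type $n+1$.
By \ref{T:block}, it sends the vector into $C_{n+1}$.
\item
It is a block of type $n+2$.
By \ref{T:block}, it sends the vector into $C_{n+2}$.
\end{itemize}
In each case, we arrive in some $C_{n'}$ with $n'>n$.
By \ref{S:blocks} and maximality of the run, the next token, if there is one, does not belong to $\cB_{n'}$.
Hence the final vector is orthogonal to $C_0$.
\end{proof}

\subsection{The trace}

\begin{lem}
\label{lem:Span}
The algebra $\cU$ is spanned by $Z$ and the strict strings.
\end{lem}
\begin{proof}
Give weight $1$ to a letter and weight $8$ to an element of $\cB_n^{>7}$.
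Products of such tokens span $\cU$ together with $Z$, and we induct on their weight.
Factors from $Z$ may always be absorbed into a neighboring token.

Two adjacent letters of the same type multiply to the sum of a letter and an element of $Z$.
If there are no such letters and the product is not a strict string, then it contains consecutive tokens of total weight at least $9$ which belong to one $\cB_n$.
By \ref{F:split}, their product is a sum of terms of weight at most $8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Triangle}]
We show $\varphi(ax)=\varphi(xa)$ when $a$ is a letter or lies in $Z$, and $x$ is a strict string or lies in $Z$.
If $a\in Z$, this follows from Lemma \ref{lem:Escape}.
If $a$ is a letter of type $n$, and $x$ lies in $Z$ or is a single letter of type $n$, it holds because $\varphi|_{\cA_n}=\tau$.

In the remaining cases, we claim $ax$ is a sum of strings.
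If $x$ begins with a letter of the same type as $a$, we either replace this letter by another one or delete it, and something remains after deleting it.
If $x$ begins with a block of a face to which $a$ belongs, we absorb $a$ into this block, which then lies in $\cB_i^{>6}$ for that face $\cB_i$.
Otherwise, $ax$ is a string with runs of length at most $9$.
By symmetry, $xa$ is also a sum of strings, so $\varphi(ax)=0=\varphi(xa)$.

Thus $\varphi$ is a tracial state by Lemma \ref{lem:Span}.
By \ref{F:split} and Lemma \ref{lem:Escape}, it restricts to $\tau$ on each $\cB_n$.
The weak closure $U$ of $\cU$ in the GNS representation of $\varphi$ is the required algebra.
\end{proof}

We call $U$ the \emph{von Neumann algebra of the triangle}.
Since strings are closed under multiplication by $Z$, they lie in the kernel of $E_Z:U\to Z$.

\subsection{A relative commutant}

\begin{prop}
\label{prop:Commutant}
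Suppose $u\in\cA_1$, $v_2\in\cA_2^\circ$, and $v_3\in\cA_3^\circ$ are neutral unitaries, and $E_Z(u^p)=0$ for all $p\neq0$.
Then $\{u,v_2,v_3\}'\cap U=Z$.
\end{prop}
\begin{proof}
Call a string \emph{protected} if it begins with $v_3^*v_2^*$ and ends with $v_2v_3$.
Let $x$ be a strict string with $k$ tokens.
For $r=k+10$, set
$$
g=g_1g_2\cdots g_{3r}:=(uv_2v_3)(u^2v_2v_3)\cdots(u^rv_2v_3),
\qquad
g^{(i)}:=g_{i+1}\cdots g_{3r}.
$$
We claim that $g^*xg$ is a sum of protected strings.

Whenever an end token of $x$ is a letter of the same type as the adjacent letter of $g^*$ or $g$, we multiply the two and split the product into a letter and an element of $Z$.
In the first term, there is no further cancellation at that end.
In the second term, $x$ has lost a token, and we repeat.
Consider a resulting term in which some of $x$ remains.
If an end token is a block, we absorb into it the adjacent letters which belong to its face.
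Any three consecutive letters of $g$ have different types.
So a block absorbs at most two letters on each side, and a run grows by at most two letters on each side.
As $x$ was strict, this term is a string.
It is protected because we have used at most $k+3$ letters from each of $g^*$ and $g$.

The other terms have the form $\zeta\, g^{(i)*}g^{(j)}$ with $\zeta\in Z$ and $i,j\leq k+3$.
If $i\not\equiv j \pmod 3$, this is a protected string.
If $i\equiv j\pmod 3$ and $i\neq j$, then at most two pairs of letters cancel, after which two different powers of $u$ merge into a letter.
We again get a protected string.
The terms with $i=j$ lie in $Z$, so their sum is $E_Z(g^*xg)=E_Z(x)=0$.
This proves the claim.

Set $y_p:=u^{-p}g^*xgu^p$ for $p\geq1$.
For $p\neq q$, the claim shows $y_p^*y_q$ is a sum of strings.
So the $y_p$ are pairwise orthogonal, and they have the same $2$-norm.
If $\xi\in U$ commutes with $u,v_2,v_3$, then $\tau(\xi^*x)=\tau(\xi^*y_p)\to0$.
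By Lemma \ref{lem:Span}, $\xi\in Z$.
\end{proof}

\section{A finite dimensional face}
\label{sec:Finite}

We now construct the algebra responsible for property (T).
Given a Hilbert bimodule over an algebra and a subset $K$ of that algebra, we write $P_K$ for the projection onto the $K$-central vectors.

\begin{prop}
\label{prop:Finite}
There are an even integer $m\geq40$ and a finite dimensional tracial von Neumann algebra $F$, whose unitary group contains copies of $I=\bbZ/m\times\bbZ/2$ and $K=\bbZ/m$, with the following properties.
Here $K_1:=\bbZ/m\times0\subset I$.
\begin{enumerate}[label={\rm(\arabic*)}]
\item
Every nontrivial element of $I*K$ with at most $200$ letters has trace zero in $F$.
\item
In every Hilbert $F$-bimodule, $\|P_{K_1}P_K-P_F\|\leq1/4$.
\item
The groups $K_1$ and $K$ generate $F$.
\end{enumerate}
\end{prop}
\begin{proof}
Since free groups are residually finite, there is a finite group $G_0$ which satisfies no nontrivial law of length at most $200$.
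Let $G:=G_0^n$ and $m:=2n^2$ with $n$ large.
For $i\in I$, choose $s_i\in G$ and $\epsilon_i\in\{\pm1\}$ independently and uniformly at random.
We set
$$
F:=\Mat_I(\bbC)\otimes\bbC[G],
\qquad
t_h:=\sum_{i\in I}e_{i+h,i}\otimes1,
\qquad
v:=\sum_{i\in I}\epsilon_ie_{ii}\otimes s_i.
$$
We embed $I$ by $h\mapsto t_h$, and we let $K$ be generated by $vt_{(1,1)}v^*$.
We show that (1) and (2) hold with probability tending to $1$ as $n\to\infty$.

For (1), an element of $I\setminus\{0\}$ has trace zero.
Any other element under consideration is a monomial matrix whose nonzero entries are, up to sign, nontrivial reduced words of length at most $200$ in the $s_i^{\pm1}$.
Such a word is trivial in $G$ with probability at most $(1-|G_0|^{-200})^n$, and the number of such words is polynomial in $n$.

For (2), every $F$-bimodule has the form $\Mat_I(\bbC)\otimes\cK$ for a $\bbC[G]$-bimodule $\cK$.
For $c\in I$, the vectors $\sum_ie_{i,i+c}\otimes\xi_i$ form a subspace which is invariant under conjugation by $I$ and by $v$.
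Such a vector is $K_1$-central if and only if $\xi_i$ is constant on the two cosets of $K_1$.
It is $K$-central if and only if $\xi_i=T_i\eta_i$, where $\eta_i$ is constant on the two cosets of $\langle(1,1)\rangle$ and
$$
T_i\eta:=\epsilon_i\epsilon_{i+c}\,s_i\eta s_{i+c}^{-1}.
$$
We identify both spaces of central vectors isometrically with $\cK\oplus\cK$.
Then $P_{K_1}P_K$ is given by the $2\times2$ matrix with entries
\begin{equation}
\label{eq:Entries}
\frac1m\sum_{i\in X\cap X'}T_i,
\end{equation}
where $X$ and $X'$ run over the two kinds of cosets, and $|X\cap X'|=m/2$.

If $c=0$, the $T_i$ are independent, and their mean is the projection $\Pi$ onto the $G$-central vectors of $\cK$.
The matrix with all entries $\Pi/2$ represents $P_F$.
If $c\neq0$, then $P_F$ vanishes on our subspace, and the $T_i$ have mean zero.
Each pair $\{i,i+c\}$ meets at most two others, so the $T_i$ split into three independent families.

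The norm of an element of $\bbC[G\times G]$ is attained in the regular representation, which has dimension $e^{O(n)}$.
By the matrix Hoeffding inequality \cite[Thm.~1.3]{Tro12}, the probability that \eqref{eq:Entries} differs from its mean by more than $1/8$ in this norm is at most $e^{O(n)-\delta m}$ for an absolute constant $\delta>0$.
There are only $8m$ entries to consider as $c$ varies, so (2) follows.

By (2), a vector which is central for $K_1$ and $K$ is $F$-central.
We apply this in the bimodule $B(L^2F)$ to the projection onto the subalgebra generated by $K_1$ and $K$.
This subalgebra is then a left ideal containing $1$, which proves (3).
\end{proof}

The next lemma is the bimodule version of a criterion from \cite{DJ02,EJ10}.
A ${\rm II}_1$ factor $R$ has property (T) if there are a finite subset $X\subset R$ and an $\varepsilon>0$ with the following property:
every Hilbert $R$-bimodule with a unit vector $\xi$ satisfying $\max_{x\in X}\|x\xi-\xi x\|<\varepsilon$ has a nonzero central vector.

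\begin{lem}
\label{lem:T}
Suppose a ${\rm II}_1$ factor $R$ is generated by finite groups of unitaries $K_1,K_2,K_3$, and
$\|P_{K_i}P_{K_j}-P_{K_i\cup K_j}\|\leq1/4$ for $i<j$ in every Hilbert $R$-bimodule.
Then $R$ has property {\rm(T)}.
\end{lem}
\begin{proof}
Put $q_i:=1-P_{K_i}$.
By the structure theorem for two projections, the nonzero spectrum of $q_i+q_j$ lies in $[3/4,2]$.
Thus $q_iq_j+q_jq_i\geq-\frac14(q_i+q_j)$, and $\Delta:=q_1+q_2+q_3$ satisfies $\Delta^2\geq\Delta/2$.
The kernel of $\Delta$ consists of the $R$-central vectors.
Since $\|q_i\xi\|\leq\max_{k\in K_i}\|k\xi-\xi k\|$, we may take $X=K_1\cup K_2\cup K_3$ and $\varepsilon=1/3$.
\end{proof}

\section{The faces associated to a family of subfactors}
\label{sec:Absorbing}

In this section, we choose the base $Z$ and build two infinite dimensional faces.
They share one subalgebra, which we embed in them in two different ways.
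The difference between the embeddings encodes the elements we wish to absorb into $R$.

\subsection{The base algebra}
\label{sec:Base}

Let $(\cP^a_\bullet)_a$ be as in Theorem \ref{thm:Main}.
By \cite{Pop95,Jon99}, each $\cP_\bullet^a$ is the planar algebra of an extremal subfactor with separable predual.
We use Popa's symmetric enveloping algebra in the following form.

\begin{thm}[{\cite[\S1]{Pop99}}]
Let $M_0\subset M_1$ be an extremal finite index inclusion of ${\rm II}_1$ factors, with Jones tower $(M_n)_{n\geq0}$ and Jones projections $e_n\in M_{n+1}$.
There is a ${\rm II}_1$ factor $S$ containing this tower and a copy of $M_1^{\rm op}$ commuting with $M_1$, such that $Z:=\langle M_1^{\rm op},e_1\rangle$ is the basic construction of $M_0^{\rm op}\subset M_1^{\rm op}$, $M_0'\cap S=Z$, and $Z'\cap S=M_0$.
\end{thm}

We apply this theorem for each $a$ and take the tensor product over $a$.
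We also tensor the $a$-th tower with the first algebras of all the other towers, which does not change its planar algebra.
We obtain ${\rm II}_1$ factors $N,Z\subset S$, where $N$ has separable predual, such that:
\begin{enumerate}[label={\rm(B\arabic*)}]
\item
\label{B:commutants}
$N'\cap S=Z$ and $Z'\cap S=N$.
\item
For each $a$, there is a Jones tower $N=M_0^a\subset M_1^a\subset\cdots$ in $S$ with planar algebra $\cP^a_\bullet$.
\item
\label{B:opposite}
For each $a$, there are subfactors $Z_0^a\subset Z_1^a$ commuting with $M_1^a$ whose basic construction is $Z=\langle Z_1^a,e_1^a\rangle$.
\end{enumerate}
This $Z$ is our base from now on.
Amalgamating over an algebra which contains the higher relative commutants is an idea from \cite{Pop93,Pop95}.

We fix $a$ and drop it from the notation.
Let $\{b_i\}_{i=1}^r$ be a Pimsner-Popa basis for $M_1$ over $N$, and let $\{c_l\}$ be one for $Z_1$ over $Z_0$, so that $\sum_ib_ie_1b_i^*=1=\sum_lc_le_1c_l^*$.
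For a neutral element $k$ of a tracial von Neumann algebra $U\supset S$, define
\begin{equation}
\label{eq:Coefficients}
\alpha(k)_{ij}:=\sum_lc_le_1b_i^*\,k\,b_je_1c_l^*.
\end{equation}

\begin{lem}
\label{lem:Coefficients}
The map $\alpha$ is a normal $*$-homomorphism from $Z'\cap U$ to $\Mat_r(Z'\cap U)$, with $\alpha(1)\in\Mat_r(N)$ and $kb_j=\sum_ib_i\alpha(k)_{ij}$.
\end{lem}
\begin{proof}
The element $y:=e_1b_i^*kb_je_1$ commutes with $Z_0$.
So for $c\in Z_1$,
$$
\alpha(k)_{ij}ce_1=\sum_lc_lE_{Z_0}(c_l^*c)y=cy,
$$
and similarly $e_1c\,\alpha(k)_{ij}=yc$.
Hence $\alpha(k)_{ij}$ commutes with $Z=\spann(Z_1e_1Z_1)$, and $\alpha(k)_{ij}e_1=y$.

The map $x\mapsto xe_1$ is injective on $Z_1'\cap U$, since there $x=\sum_lc_lxe_1c_l^*$.
After multiplying on the right by $e_1$, both the multiplicativity of $\alpha$ and the formula for $kb_j$ follow from $\sum_ib_ie_1b_i^*=1$.
Finally, $\alpha(1)_{ij}=E_N(b_i^*b_j)$.
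\end{proof}

When $k$ is unitary, so is $\hat\alpha(k):=\alpha(k)+1-\alpha(1)$.
Its entries are neutral, and they lie in the $*$-algebra generated by $S$ and $k$, with no closure needed.

\subsection{Patterns}

Let $m$ be as in Proposition \ref{prop:Finite}.
We set $\widetilde K:=\bbZ/m\times\bbZ/2\times\bbZ/2$, with subgroups and a distinguished involution
$$
K_1:=\bbZ/m\times0\times0,
\qquad
I_2:=\bbZ/m\times\bbZ/2\times0,
\qquad
I_3:=\bbZ/m\times0\times\bbZ/2,
\qquad
z:=(0,1,1).
$$
For $j=2,3$, let $F_j$ be a copy of $F$ in which $I_j$ plays the role of $I$, and write $K_j$ for its copy of $K$.
Let $G_j$ be the $*$-algebra generated by $\bbC[\widetilde K]$ and $F_j$ in their free product with amalgamation over $\bbC[I_j]$.
We define
$$
\cC_j:=S*(G_j)_Z.
$$
Until \S\ref{sec:Edge}, we fix $j$ and write $I,K,G,\cC$ for $I_j,K_j,G_j,\cC_j$.

The group $\Gamma:=\widetilde K*K$ maps to the unitaries of $G$, and its image spans $G$.
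An \emph{$I$-segment} of $g\in\Gamma$ is a maximal subword of its reduced form with letters in $I\cup K$.
We call $g$ \emph{tame} if its $I$-segments have length at most $65$.

\begin{defn}
A \emph{pattern} is a tuple $(g_0,\dots,g_p)$ in $\Gamma$ with $p\geq0$ and $g_1,\dots,g_{p-1}\neq1$.
Its \emph{space} is $Zg_0$ if $p=0$, and otherwise
$$
\spann(g_0S^\circ g_1S^\circ\cdots S^\circ g_p)\subset\cC.
$$
The pattern is \emph{tame} if every $g_i$ is tame.
\end{defn}

\begin{lem}
\label{lem:Patterns}
The spaces of distinct tame patterns are orthogonal.
If $\cV$ is a sum of spaces of tame patterns, then $\cC=\cV+\cV^\perp$.
\end{lem}
\begin{proof}
Suppose $g\neq1$ has $I$-segments of length at most $131$.
Write $g=h_0z_1h_1\cdots z_ph_p$ with $z_i\in\widetilde K\setminus I$, where the $h_i$ are the $I$-segments, and $h_0$ and $h_p$ may be empty.
If $p=0$, then $\tau(g)=0$ by Proposition \ref{prop:Finite}(1).
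If $p\geq1$, then each nonempty $h_i$ contains a letter from $K$, so $E_{\bbC[I]}(h_i)=0$ for the same reason.
Thus $g$ is a reduced word in the amalgamated free product $G$, and again $\tau(g)=0$.

It follows that the tame elements are orthonormal in $G$.
Each $\gamma\in G$ is orthogonal to all but finitely many of them, since $\gamma$ is orthogonal to all sufficiently long reduced words, and there are finitely many tame elements for each $p$.

Now $\cC$ is spanned by $G_Z$ and the products $\gamma_0s_1\gamma_1\cdots s_p\gamma_p$, where $s_i\in S^\circ$, $\gamma_i\in G$, and $\tau(\gamma_i)=0$ for $0<i<p$.
Products with different $p$ are orthogonal.
As $G$ commutes with $Z$, for fixed $p$ their inner product is that of $L^2(G)^{\otimes(p+1)}\otimes(S^\circ)^{\otimes_Zp}$.
This proves the first statement.
It also shows that the projection of such a product onto $\overline{\cV}$ is
$$
\sum_{(g_0,\dots,g_p)}\Big(\prod_i\tau(g_i^{-1}\gamma_i)\Big)\,g_0s_1g_1\cdots s_pg_p,
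$$
summed over the patterns of this length occurring in $\cV$.
The sum is finite, so it lies in $\cV$.
The same argument applies to $G_Z$.
\end{proof}

\subsection{A large free subalgebra}

Choose $36$ distinct nontrivial elements $\kappa_{s,i}\in K$, for $1\leq s\leq3$ and $1\leq i\leq12$, and set
$$
\lambda_s:=\kappa_{s,1}z\,\kappa_{s,2}z\cdots\kappa_{s,12}z\in\Gamma.
$$
Inside $\cC$, we have the subalgebras
$$
\cE:=S*Z[\widetilde K],
\qquad
\cD:=S*Z[K],
\qquad
\cD_s:=\lambda_s\cD\lambda_s^{-1}.
$$
Let $\widehat\cA$ be the algebra generated by $\cE$, $\cD_1$, $\cD_2$, and $\cD_3$.

\begin{prop}
\label{prop:BigFace}
We have $\widehat\cA=\cE*\cD_1*\cD_2*\cD_3$, and $(\cC;\widehat\cA,Z[K])$ is a face.
\end{prop}
\begin{proof}
We first record a cancellation property of $\Gamma$.
Suppose $g\in\Gamma$ has at most $8$ letters from $K$.
Then the reduced form of $g\lambda_t$ ends with $z$, and that of $\lambda_s^{-1}g$ begins with $z$.
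Moreover, the reduced form of $\lambda_s^{-1}g\lambda_t$ begins and ends with $z$, unless $g=1$ and $s=t$.
Indeed, cancellation either stops before $g$ is used up, or it leaves $h^{-1}h'$, where $h$ and $h'$ are final subwords of $\lambda_s$ and $\lambda_t$ with at least three letters from $K$.
If $h\neq h'$, then since the $\kappa_{s,i}$ are distinct, at most one more pair of letters $z$ cancels.
If $h=h'$, then $s=t$ and $g=1$.

By a \emph{monomial}, we mean a product of elements of $S^\circ$, $\widetilde K\setminus\{1\}$, and $K\setminus\{1\}$ in which adjacent factors come from different sets.
Consider a product
\begin{equation}
\label{eq:Product}
y_0(\lambda_{s_1}d_1\lambda_{s_1}^{-1})y_1\cdots(\lambda_{s_p}d_p\lambda_{s_p}^{-1})y_p.
\end{equation}
Here each $d_i$ is a nonempty monomial in $\cD$, and each $y_i$ is a monomial with at most $8$ factors from $K$.
We require $y_i$ to be nonempty if $s_i=s_{i+1}$, and $y_0$ to be nonempty if $p=0$.

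We reduce each $\lambda_{s_i}^{-1}y_i\lambda_{s_{i+1}}$, as well as the two end pieces, using only the multiplication of $\Gamma$.
By the first paragraph, each $d_i$ then has the letter $z$ on both sides.
So \eqref{eq:Product} becomes a nonempty monomial.
Each reduced piece has at most $32$ letters from $K$, and $z\notin I$, so the pattern of this monomial is tame.
By Lemma \ref{lem:Patterns}, it is orthogonal to $Z$.
As the factors from $S^\circ$ vary, these products span the whole space of the pattern, up to coefficients in $Z$.

An alternating product of centered elements of $\cE,\cD_1,\cD_2,\cD_3$ is a sum of products \eqref{eq:Product} with coefficients in $Z$.
This proves freeness, and it shows that such alternating products span $\widehat\cA^\circ$.
A word of length between $1$ and $16$ for $(\widehat\cA,Z[K])$ has at most $8$ letters from $Z[K]$, so it too is a sum of products \eqref{eq:Product}.
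This proves \ref{F:girth}.
It also shows that $\cC^{\leq7}$ is a sum of spaces of tame patterns, so \ref{F:split} follows from Lemma \ref{lem:Patterns}.
\end{proof}

\begin{lem}
\label{lem:BrownCopies}
Given positive integers $(n_p)_{p\geq1}$, let $W$ be the free product of the $W_{n_p}$ over $\bbC$, with generating matrices $w_p$.
Then $\cD_2*\cD_3$ contains a complemented copy of $W_Z$ such that the entries of $w_p$ lie in the $*$-algebra generated by $N$ and $G$.
If $n_p=1$, then $w_p\in G$.
\end{lem}
\begin{proof}
Put $S':=\lambda_2S\lambda_2^{-1}$ and $H:=\lambda_2K\lambda_2^{-1}*\lambda_3K\lambda_3^{-1}$.
Then $S'*Z[H]$ is complemented in $\cD_2*\cD_3$.
The group $H$ contains a free group with basis $t,\mu_1,\mu_2,\dots$, and the algebras $t^pS't^{-p}$ and $Z[\langle\mu_p\rangle]$, for $p\geq1$, are free over $Z$.
The algebra they generate is a sum of some of the pairwise orthogonal spaces $Zh_0$ and $\spann(h_0S'^\circ h_1\cdots S'^\circ h_q)$ which make up $S'*Z[H]$.
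So it is complemented.

Choose a unital copy of $\Mat_{n_p}(\bbC)$ in $t^p\lambda_2N\lambda_2^{-1}t^{-p}$.
Together with $Z$, it generates a weakly closed copy of $\Mat_{n_p}(\bbC)_Z$ in $t^pS't^{-p}$.
We define $w_p$ from these matrix units and $\mu_p$ by \eqref{eq:Brown}.
As $W_n$ is complemented in $\Mat_n(\bbC)\otimes W_n$, the lemma follows.
\end{proof}

\subsection{The common subalgebra}
\label{sec:Edge}

We restore the index $j\in\{2,3\}$ as a superscript on $\lambda_1$, $\cD_1$, $\widehat\cA$, and $w_p$.
The algebra $\cE$ does not depend on $j$.
Let $(x_p,j_p)_{p\geq1}$ enumerate the following pairs:
\begin{enumerate}[label={\rm(X\arabic*)}]
\item
\label{X:N}
$(u,2)$, where $u$ runs over a countably infinite set of unitaries which generates $N$,
\item
\label{X:K1}
$(\hat\alpha^a(k),2)$, for all $a$ and all $k\in K_1$, and
\item
\label{X:Kj}
$(\lambda_1^j\,\hat\alpha^a(k)\,(\lambda_1^j)^{-1},j)$, for all $a$, all $j\in\{2,3\}$, and all $k\in K_j$.
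\end{enumerate}
Each $x_p$ is a unitary matrix, say of size $n_p$, with neutral entries in $\cE*\cD_1^{j_p}$.
We take $W$ as in Lemma \ref{lem:BrownCopies} for these sizes, and we set
$$
\cA_1:=\cE*W_Z.
$$

\begin{prop}
\label{prop:Faces}
For $j=2,3$, there is an embedding $\iota_j:\cA_1\to\cC_j$ which is the identity on $\cE$, satisfies
$$
\iota_j(w_p)=
\begin{cases}
x_pw_p^j&\text{if }j=j_p\\
w_p^j&\text{if }j\neq j_p,
\end{cases}
$$
and makes $(\cC_j;\iota_j(\cA_1),Z[K_j])$ a face.
\end{prop}
\begin{proof}
By Proposition \ref{prop:BigFace} and Lemma \ref{lem:BrownCopies}, $\cE*\cD_1^j*W_Z$ is complemented in $\widehat\cA^j$.
For each $p$ with $j_p=j$, Lemma \ref{lem:Twist} gives an automorphism of this algebra which sends $w_p^j$ to $x_pw_p^j$ and fixes all other free factors.
These automorphisms commute, and each element is moved by only finitely many of them.
Their product is therefore a trace-preserving automorphism, and we let $\iota_j$ be its restriction to $\cE*W_Z$.
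The range of $\iota_j$ is complemented in $\widehat\cA^j$ and contains $\cE$, so Lemma \ref{lem:Subface} applies.
\end{proof}

\section{The realization theorem via towers of algebras}
\label{sec:Realization}

We can now assemble the triangle and prove Theorem \ref{thm:Main}.
We first construct the factor $R$, and we then identify the towers over it.

\subsection{The property (T) factor}

Let $\cA_1$ be as in \S\ref{sec:Edge}, and let $\cA_2:=Z[K_2]$ and $\cA_3:=Z[K_3]$.
We take
$$
\cB_1:=\cC_2,
\qquad
\cB_2:=F_Z,
\qquad
\cB_3:=\cC_3,
$$
where in $\cB_2$, the groups $K_2$ and $K_3$ play the roles of $K_1$ and $K$ from Proposition \ref{prop:Finite}.
That proposition shows $\cB_2$ is a face, with \ref{F:split} automatic since $F$ is finite dimensional.
By Proposition \ref{prop:Faces}, we have a triangle.

Let $U$ be its von Neumann algebra, and let $R\subset U$ be the von Neumann algebra generated by $K_1$, $K_2$, and $K_3$.
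Note that $S\subset U$, and that $R$ commutes with $Z$.

\begin{prop}
\label{prop:R}
The algebra $R$ has the following properties.
\begin{enumerate}[label={\rm(\arabic*)}]
\item
$N\subset R$, and $E_S(R)=N$.
\item
$\alpha^a(R)\subset\Mat_r(R)$ for every $a$.
\item
$R'\cap U=Z$.
\item
$R$ is a ${\rm II}_1$ factor with property {\rm(T)}.
\end{enumerate}
\end{prop}
\begin{proof}
By Proposition \ref{prop:Finite}(3), $R$ contains $F_2$ and $F_3$.
So it contains $\widetilde K=I_2I_3$, and therefore $G_2$ and $G_3$.
Since $\iota_2$ and $\iota_3$ agree in $U$, we have
\begin{equation}
\label{eq:Absorb}
x_p=w_p^{j'}(w_p^{j_p})^*,
\qquad\text{where }\{j_p,j'\}=\{2,3\}.
\end{equation}
For the pairs \ref{X:N}, we have $n_p=1$, so the right hand side lies in $R$ by Lemma \ref{lem:BrownCopies}.
Hence $N\subset R$.
Also $E_S(R)\subset Z'\cap S=N$ by \ref{B:commutants}, which proves (1).

Now that $N\subset R$, Lemma \ref{lem:BrownCopies} shows that every $w_p^j$ has entries in $R$.
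By \eqref{eq:Absorb} for the pairs \ref{X:K1} and \ref{X:Kj}, and because $\lambda_1^j\in R$, the matrix $\alpha^a(k)$ has entries in $R$ for all $k\in K_1\cup K_2\cup K_3$.
As $\alpha^a$ is a normal homomorphism, (2) follows.

For (3), we apply Proposition \ref{prop:Commutant} to a Haar unitary $u\in N$ and nontrivial elements $v_2\in K_2$ and $v_3\in K_3$.
Here $E_Z|_N=\tau$, because $N$ commutes with the factor $Z$.

By (3), the center of $R$ is $R\cap Z\subset Z'\cap Z=\bbC$.
So $R$ is a finite factor, and it has type ${\rm II}_1$ since it contains $N$.
Property (T) follows from Proposition \ref{prop:Finite}(2) and Lemma \ref{lem:T}.
\end{proof}

\subsection{The Realization Theorem}

We again fix $a$ and drop it from the notation.
For $n\geq0$, define
$$
R_n:=\spann(M_nR)\subset U.
$$

\begin{prop}
\label{prop:JonesTower}
The inclusion $R=R_0\subset R_1$ is an inclusion of ${\rm II}_1$ factors with Pimsner-Popa basis $\{b_i\}$, and its Jones tower is $(R_n,\tau,e_{n+1})_{n\geq0}$.
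Moreover, $E_S(R_n)=M_n$, and $E_{R_n}$ restricts to $E_{M_n}$ on $S$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:Coefficients} and Proposition \ref{prop:R}, $RM_1\subset\sum_jRb_jN\subset\sum_ib_iR$.
The Jones projections lie in $N'\cap S=Z$, so they commute with $R$.
Since $M_n$ is generated as an algebra by $M_1$ and Jones projections, $R_n$ is a $*$-algebra.

By Proposition \ref{prop:R}(1), $E_S(R_n)=M_n$.
In particular, $E_R$ restricts to $E_N$ on $S$.
If $\{b\}$ is a Pimsner-Popa basis for $M_n$ over $N$, it follows that $R_n$ is the set of $x\in U$ with $x=\sum_bbE_R(b^*x)$.
So $R_n$ is weakly closed, and $\{b\}$ is a basis for $R_n$ over $R$.
The equality $E_S(R_n)=M_n\subset R_n$ now gives $E_{R_n}|_S=E_{M_n}$.
By Proposition \ref{prop:R}(3),
\begin{equation}
\label{eq:RelativeCommutants}
R'\cap R_n=Z\cap R_n=Z\cap M_n=N'\cap M_n.
\end{equation}
Thus the center of $R_n$ lies in the center of $M_n$, and $R_n$ is a factor.

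By the recognition lemma for the basic construction (\cite[Lem.~2.15]{JP11}, \cite[\S4.3]{CHPS}), it remains to check the following for $n\geq1$.
\begin{itemize}
\item
(Implementation)
For $y\in M_n$ and $k\in R$, we have $e_nyke_n=E_{M_{n-1}}(y)ke_n=E_{R_{n-1}}(yk)e_n$.
\item
(Markov property)
We have $E_{R_n}(e_n)=E_{M_n}(e_n)=[M_1:N]^{-1}$, and $[R_1:R]=\sum_ib_ib_i^*=[M_1:N]$.
\item
(Generation)
We have $R_{n+1}=\spann(M_ne_nM_nR)=\spann(R_ne_nR_n)$.
\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
By \eqref{eq:RelativeCommutants}, $R'\cap R_n=\cP_{n,+}$.
Since $R_1$ is generated by $M_1$ and $R$, we also have
$$
R_1'\cap R_{n+1}=M_1'\cap M_{n+1}=\cP_{n,-}.
$$
By \cite[\S4.2]{CHPS}, following \cite[Lem.~2.49]{JP11}, a family of unital $*$-homomorphisms between box spaces is a map of planar $\dag$-algebras once it preserves the Jones projections, the two inclusions, and the two cappings.
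We check this for the identity maps.

The Jones projections and the inclusions are the same for both towers.
Put $d:=[M_1:N]^{1/2}$.
Right capping is $d$ times the conditional expectation, and these agree by Proposition \ref{prop:JonesTower}.
Left capping is $x\mapsto d^{-1}\sum_ib_ixb_i^*$ for both towers, because $\{b_i\}$ is a Pimsner-Popa basis for both inclusions.

Hence the planar algebra of $R\subset R_1$ is $\cP_\bullet$.
It is spherical, so the inclusion is extremal.
The factor $R$ has property (T) by Proposition \ref{prop:R}, and property (T) passes to finite index extensions \cite[\S4.1]{Pop86}.
Since $R$ does not depend on $a$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Main}]
For (1), countability is necessary by Theorem \ref{thm:Countable}.
Conversely, apply Theorem \ref{thm:Main} to the Temperley-Lieb-Jones planar algebras with the given indices.
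The inclusions $R\subset R_1^a$ are irreducible, and their downward basic constructions are irreducible subfactors of $R$ with the same indices.

For (2), suppose a unitary tensor category is generated by an object $X$.
It is the even part of the subfactor planar algebra of the object $1\oplus X\oplus\overline X$.
So it is equivalent to the category of $R$-bimodules generated by the corresponding $L^2(R_1)$.
By Ocneanu rigidity \cite{ENO05} and uniqueness of the unitary structure \cite{Reu23}, there are only countably many unitary fusion categories, and we may treat them together.
\end{proof}

\begin{rem}
For a family with one member, the proof starts from an arbitrary extremal subfactor $N\subset M_1$ with separable predual.
It embeds this subfactor, as a nondegenerate commuting square, into an inclusion of property (T) factors with the same standard invariant.
We do not determine which other subfactors $R$ has, nor whether $R$ can be chosen to be Connes embeddable.
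\end{rem}

{\footnotesize
\begin{thebibliography}{CHPS21}

\bibitem[BO08]{BO08}
I.~Belegradek and D.~Osin, \emph{Rips construction and Kazhdan property (T)}, Groups Geom. Dyn. \textbf{2} (2008), 1--12.

\bibitem[Bro81]{Bro81}
L.~G. Brown, \emph{Ext of certain free product $C^*$-algebras}, J. Operator Theory \textbf{6} (1981), 135--141.

\bibitem[CDI23]{CDI23}
I.~Chifan, D.~Drimbe, and A.~Ioana, \emph{Embedding universality for ${\rm II}_1$ factors with property (T)}, Adv. Math. \textbf{417} (2023).

\bibitem[CHPS21]{CHPS}
D.~Coles, P.~Huston, D.~Penneys, and S.~Srinivas, \emph{The module embedding theorem via towers of algebras}, J. Funct. Anal. \textbf{280} (2021).

\bibitem[CJ85]{CJ85}
A.~Connes and V.~F.~R. Jones, \emph{Property T for von Neumann algebras}, Bull. London Math. Soc. \textbf{17} (1985), 57--62.

\bibitem[CL25]{CL25}
I.~Chifan and J.~Lim, \emph{Property (T) group factors whose Jones index set equals all positive integers}, 2025, arXiv:2511.04822.

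\bibitem[DJ02]{DJ02}
J.~Dymara and T.~Januszkiewicz, \emph{Cohomology of buildings and their automorphism groups}, Invent. Math. \textbf{150} (2002), 579--627.

\bibitem[dlH95]{dlH95}
P.~de~la Harpe, \emph{Operator algebras, free groups and other groups}, Ast\'erisque \textbf{232} (1995), 121--153.

\bibitem[EJ10]{EJ10}
M.~Ershov and A.~Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. \textbf{179} (2010), 303--347.

\bibitem[ENO05]{ENO05}
P.~Etingof, D.~Nikshych, and V.~Ostrik, \emph{On fusion categories}, Ann. of Math. (2) \textbf{162} (2005), 581--642.

\bibitem[Exa26]{FG26}
\emph{Examples of property (T) ${\rm II}_1$ factors with nontrivial fundamental groups}, preprint, 2026, arXiv:2612.11177.

\bibitem[Jon83]{Jon83}
V.~F.~R. Jones, \emph{Index for subfactors}, Invent. Math. \textbf{72} (1983), 1--25.

\bibitem[Jon99]{Jon99}
V.~F.~R. Jones, \emph{Planar algebras, I}, 1999, arXiv:math.QA/9909027.

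\bibitem[JP11]{JP11}
V.~F.~R. Jones and D.~Penneys, \emph{The embedding theorem for finite depth subfactor planar algebras}, Quantum Topol. \textbf{2} (2011), 301--337.

\bibitem[LMW19]{LMW19}
A.~Lubotzky, J.~F. Manning, and H.~Wilton, \emph{Generalized triangle groups, expanders, and a question of Agol and Wise}, Comment. Math. Helv. \textbf{94} (2019), 53--66.

\bibitem[McC92]{McC92}
K.~McClanahan, \emph{$C^*$-algebras generated by elements of a unitary matrix}, J. Funct. Anal. \textbf{107} (1992), 439--457.

\bibitem[OW07]{OW07}
Y.~Ollivier and D.~T. Wise, \emph{Kazhdan groups with infinite outer automorphism group}, Trans. Amer. Math. Soc. \textbf{359} (2007), 1959--1976.

\bibitem[Pop86]{Pop86}
S.~Popa, \emph{Correspondences}, INCREST preprint 56, 1986.

\bibitem[Pop93]{Pop93}
S.~Popa, \emph{Markov traces on universal Jones algebras and subfactors of finite index}, Invent. Math. \textbf{111} (1993), 375--405.

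\bibitem[Pop95]{Pop95}
S.~Popa, \emph{An axiomatization of the lattice of higher relative commutants of a subfactor}, Invent. Math. \textbf{120} (1995), 427--445.

\bibitem[Pop99]{Pop99}
S.~Popa, \emph{Some properties of the symmetric enveloping algebra of a subfactor, with applications to amenability and property T}, Doc. Math. \textbf{4} (1999), 665--744.

\bibitem[Pop23]{Pop23}
S.~Popa, \emph{$W^*$-representations of subfactors and restrictions on the Jones index}, Enseign. Math. (2) \textbf{69} (2023), 149--215.

\bibitem[PS03]{PS03}
S.~Popa and D.~Shlyakhtenko, \emph{Universal properties of $L(\mathbf F_\infty)$ in subfactor theory}, Acta Math. \textbf{191} (2003), 225--257.

\bibitem[Reu23]{Reu23}
D.~Reutter, \emph{Uniqueness of unitary structure for unitarizable fusion categories}, Comm. Math. Phys. \textbf{397} (2023), 37--52.

\bibitem[Rip82]{Rip82}
E.~Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. \textbf{14} (1982), 45--47.

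\bibitem[Sta91]{Sta91}
J.~R. Stallings, \emph{Non-positively curved triangles of groups}, Group theory from a geometrical viewpoint (Trieste, 1990), World Scientific, 1991, 491--503.

\bibitem[Tro12]{Tro12}
J.~A. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. \textbf{12} (2012), 389--434.

\end{thebibliography}
}
\end{document}
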